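# Modular hyperbolas, formal flows and Selberg's conjecture on sums of Kloosterman sums over $\mathbb F_q[t]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the sum of the Kloosterman sums $S(a,b;c)$ over the moduli $c\in\mathbb F_q[t]$ of a given degree, uniformly in $a$ and $b$. For every $\varepsilon>0$, this gives the estimate conjectured by Selberg, with exponent $\varepsilon$, in all sufficiently large characteristics. The new range is $|c|^2<|ab|$, where the Ramanujan conjecture does not suffice. We also obtain cases of the twisted Linnik–Selberg conjecture. The proof rests on a vanishing theorem for an exponential sum on the variety $xy-cs=ab$.

## Introduction

Let $k=\mathbb F_q$ be a finite field of odd characteristic $p$, and let $\psi$ be a nontrivial additive character of $k$. For $f\in k((t^{-1}))$ put $|f|=q^{\deg f}$, let $\operatorname{res}f$ be the coefficient of $t^{-1}$, and put $e(f)=\psi(\operatorname{res}f)$. The Kloosterman sum to a monic modulus $c\in k[t]$ is
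$$S(a,b;c)=\sum_{x\in(k[t]/c)^\times}e\Big(\frac{ax+b\bar x}{c}\Big),\qquad x\bar x\equiv1\bmod c.$$

For $T\ge1$, a monic polynomial $\delta$ and any $c_0\in k[t]$, let $\mathcal M_T(\delta,c_0)$ be the set of monic $c$ of degree $T$ with $c\equiv c_0\bmod\delta$. Weil's bound estimates the sum of $S(a,b;c)$ over this set by roughly $q^{3T/2}$. The conjecture of Linnik [Li] and Selberg [Se], in the uniform form given by Sarnak and Tsimerman [ST], predicts for nonzero $a,b$ that
$$\sum_{c\in\mathcal M_T(\delta,c_0)}S(a,b;c)\ll_{q,\delta,\varepsilon}|ab|^\varepsilon q^{(1+\varepsilon)T}.\tag{S}$$
Over $k[t]$, Sardari and Zargar state it for $c_0=0$, as the case $g=1$ of [SZ, Conjecture 1.4].

Throughout, $C(q,\delta)$ denotes a quantity depending only on $q$ and $\delta$. The theorems carry the numbers they have in the text.

**Theorem 3.** *For all nonzero $a,b\in k[t]$ and all $T\ge1$,*
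$$\Big|\sum_{c\in\mathcal M_T(\delta,c_0)}S(a,b;c)\Big|\le C(q,\delta)\,T\,37^{\deg ab}\,q^{T+T/2p}.$$
*In particular, (S) holds with a given $\varepsilon$ whenever $p>1/(2\varepsilon)$ and $q\ge37^{1/\varepsilon}$.*

For every odd $p$, this saves a power of $q^T$ over Weil's bound in the range $\deg ab\le\frac1{11}T\log q$.

The main case is that of short moduli, where we can also insert an additive twist. Let $D,\alpha\in k[t]$ with $D\ne0$. The *degree* of the pair $(D,\alpha)$ is $n=\max(\deg D,2\deg\alpha)$. The pair is *non-resonant* if $\deg(\alpha^2-4D)=n$. This is automatic unless $2\deg\alpha=\deg D$, and then it excludes at most two values of the leading coefficient of $\alpha$. Put
$$\nu=\nu(n,T)=\#\{\,0\le i<T:\ 2i\equiv n\bmod p\,\}\le\lceil T/p\rceil.$$

**Theorem 2.** *Let $(ab,\alpha)$ be a non-resonant pair of degree $n\ge2T-1$. Then*
$$\Big|\sum_{c\in\mathcal M_T(\delta,c_0)}S(a,b;c)\,e\Big(\frac\alpha c\Big)\Big|\le37^{n+1}\,|\delta|^{1/4}\,q^{T+\nu/2}.$$
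*If $c_0=0$, the factor $|\delta|^{1/4}$ may be omitted.*

If $p>n$, then $\nu=0$, and the power of $q$ is that of exact square-root cancellation. The twist can also be moved to a finite place.

**Theorem 4.** *Let $a,b\in k[t]$ be nonzero with $\deg ab\le2T-4$. For all $m\ge1$ and all $\alpha\in k[t]$,*
$$\Big|\sum_{c\in\mathcal M_T(\delta,0),\ t\nmid c}S(a,b;c)\,e\Big(\frac{\alpha\bar c}{t^m}\Big)\Big|\le C(q,\delta)\,T\,37^{2T+2m}\,q^{T+T/2p},$$
*where $c\bar c\equiv1\bmod t^m$.*

Over $\mathbb Z$, Kuznetsov [Ku] obtained a power saving for fixed $a,b$. Sarnak and Tsimerman [ST] made his estimate uniform. They distinguish the Linnik range, where the moduli exceed $\sqrt{ab}$, from the Selberg range below it. Their bound does not improve on Weil's for moduli below $(ab)^{1/3}$. Browning, Kumaraswamy and Steiner [BKS] conjectured the analogue of (S) with a twist $e(\alpha/c)$, for $\alpha\ll\sqrt{ab}$; see also [St].

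Over function fields, Cogdell and Piatetski-Shapiro [CPS] deduced the conjecture for fixed $a,b$ from Drinfeld's proof of the Ramanujan conjecture. This is the known untwisted case to which [SZ] refers. The spectral method is uniform in the Linnik range, as we recall in Section 5, but in the Selberg range it loses a power of $|ab|/q^{2T}$. To our knowledge no estimate of the strength of Theorem 2 was known there, even for $\alpha=0$ and $\delta=1$. Theorem 4 gives, for large $p$, a case of the twisted conjecture of [SZ], uniformly in the conductor $t^m$ of the twist.

We do not prove (S) for a single $q$ and every $\varepsilon$. Nor do we treat resonant twists, or the twists to an arbitrary modulus that [SZ] needs for Ramanujan graphs.

There are two parts. The first is geometric. In Section 1 we write the sum of $S(1,D;c)e(\alpha/c)$ over $\mathcal M_T(\delta,c_0)$ as the sum of $\psi(W)$ over a variety $X_\rho$, where $\rho$ is the remainder of $c_0$ modulo $\delta$ and $W$ is a linear function. Let $d=\deg\delta\le T$ and $d_1=\deg\gcd(c_0,\delta)$.

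**Theorem 1.** *If $(D,\alpha)$ is non-resonant of degree $n\ge2T-1$, then*
$$H^i_c(X_\rho\otimes\bar k,\mathcal L_\psi(W))=0\quad\text{for }i>2T+\lfloor d/2\rfloor-d_1+\nu.$$

The inequality $n\ge2T-1$ is exactly what allows us to degenerate the variety to a cone by rescaling $t$. Section 2 shows that the degeneration contributes nothing at a point where some formal flow moves $W$. The remaining points satisfy a Wronskian equation, like the one in the proof of the Mason–Stothers theorem, and so form a set of small dimension. Theorem 1 follows in Section 3.

The principle of bounding cohomology by the dimension of a singular locus at infinity is that of Katz [K1]. Sawin [Sa] applied this kind of argument to factorization functions in short intervals, and his estimates show the same two losses as ours: an exponential constant and an exponent $1/2p$.

The second part contains the applications. Theorems 2, 3 and 4 are proved in Sections 4, 5 and 6. Section 7 discusses the limits of the method.

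# Part I. A vanishing theorem

In this part we fix $T\ge1$, a non-resonant pair $(D,\alpha)$ of degree $n\ge2T-1$, and monic polynomials $\delta_1\mid\delta$ of degrees $d_1\le d\le T$. We put
$$M=n-2T+2\ge1.$$
The schemes of Section 1 are defined over $k$, but we work over $\bar k$ and omit Tate twists. Sheaves have coefficients in $\bar{\mathbb Q}_\ell$ with $\ell\ne p$, and $\mathcal L_\psi(f)$ is the Artin–Schreier sheaf of a function $f$.

If $c$ is monic of degree $T$ over a ring $A$ and $f\in A[t]$, then $\operatorname{res}(f/c)$ is the coefficient of $t^{T-1}$ in the remainder of $f$ modulo $c$. The pairing $(f,g)\mapsto\operatorname{res}(fg/c)$ on $A[t]/c$ is perfect. We write $\partial=d/dt$.

## 1. Hyperbolas to a variable modulus

### 1.1. The scheme $X$

Let $X\subset\mathbb A^{3T}$ be the scheme of triples of polynomials $(c,x,y)$ such that $c$ is monic of degree $T$ and
$$\delta_1\mid c,\qquad\deg(x+\alpha/2)<T,\qquad\deg(y+\alpha/2)<T,\qquad xy\equiv D\bmod c.$$
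Define
$$W=\operatorname{res}\frac{x+y+\alpha}{c}.$$
This is the coefficient of $t^{T-1}$ in $x+y+\alpha$. For $\alpha=0$ and $\delta_1=1$, the pair $(X,W)$ is essentially the rank two case, with fixed determinant, of Ngô's model for global Kloosterman integrals [N, §9.3].

Let $H$ be the affine space of polynomials of degree $<d$ that are divisible by $\delta_1$. Let $\pi:X\to H$ send $(c,x,y)$ to the remainder of $c$ modulo $\delta$, and put $X_\rho=\pi^{-1}(\rho)$.

**Lemma 1.1.1.** *We have $\dim X=2T-d_1$ and $\dim X_\rho=2T-d$.*

*Proof.* Fix $c$ and a monic divisor $g$ of $c$. The classes $x$ with $\gcd(x,c)=g$ form a set of dimension $T-\deg g$. For each of them, the solutions $y$ form either the empty set or an affine space of dimension $\deg g$. A solution exists when $g=1$. So every fibre of $(c,x,y)\mapsto c$ has dimension $T$. $\square$

### 1.2. Degeneration to a cone

Let $z$ be a new variable. For a polynomial $f$ and an integer $w\ge2\deg f$, put
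$$f^{[w]}=z^wf(z^{-2}t).$$
This is a polynomial in $z$ and $t$. Set
$$\mathbf D=D^{[2n]},\qquad\boldsymbol\alpha=\alpha^{[n]},\qquad\boldsymbol\delta=\delta^{[2d]}.$$

Let $\mathcal X$ be the scheme of tuples $(z,\rho,c,x,y)$ with $z\in\mathbb A^1$, $\rho\in H$, $c$ monic of degree $T$, and
$$\deg(x+\boldsymbol\alpha/2)<T,\quad\deg(y+\boldsymbol\alpha/2)<T,\quad xy\equiv\mathbf D\bmod c,\quad c\equiv\rho^{[2T]}\bmod\boldsymbol\delta.$$
It is closed in $\mathbb A^1\times H\times\mathbb A^{3T}$. The coordinates on the last factor are the coefficients of $t^i$, for $0\le i<T$, in $c$, $x+\boldsymbol\alpha/2$ and $y+\boldsymbol\alpha/2$. Let $\mathcal W$ be the coefficient of $t^{T-1}$ in $x+y+\boldsymbol\alpha$, and let $\Pi:\mathcal X\to H$ be the projection.

Let $j:\mathcal X^*\to\mathcal X$ be the open set $z\ne0$, and let $\iota:\mathcal X_0\to\mathcal X$ be its complement. There is an isomorphism
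$$\mathbb G_m\times X\simeq\mathcal X^*,\qquad(z,c,x,y)\mapsto\big(z,\pi(c,x,y),c^{[2T]},x^{[n]},y^{[n]}\big),\tag{1}$$
under which $W=\mathcal W/z^M$.

Let $D_n$ be the coefficient of $t^n$ in $D$. Let $\beta$ be the coefficient of $t^{n/2}$ in $-\alpha/2$, with $\beta=0$ if $n$ is odd. Non-resonance means that $\beta^2\ne D_n$. Since $\deg\rho<T$, the polynomial $\rho^{[2T]}$ vanishes at $z=0$. Hence $\mathcal X_0=H\times C$, where $C\subset\mathbb A^{3T}$ is given by
$$\deg(x-\beta t^{n/2})<T,\quad\deg(y-\beta t^{n/2})<T,\quad xy\equiv D_nt^n\bmod c,\quad t^d\mid c.\tag{2}$$

The group $\mathbb G_m$ acts on $\mathcal X$ by
$$\lambda\cdot(z,\rho,c,x,y)=\big(\lambda z,\ \rho,\ \lambda^{2T}c(\lambda^{-2}t),\ \lambda^nx(\lambda^{-2}t),\ \lambda^ny(\lambda^{-2}t)\big).$$
Under (1) this is translation on the first factor. The weights on $\mathbb A^{3T}$ are $2T-2i$ and $n-2i$ for $0\le i<T$. They are positive because $n\ge2T-1$. So the action extends to a morphism $\mu:\mathbb A^1\times\mathcal X\to\mathcal X$ over $H$, and $C$ is a cone with vertex at the origin.

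## 2. Flows

### 2.1. A local criterion

Let $Y=\operatorname{Spec}A$ be of finite type over $\bar k$. A *flow* on $Y$ is a $\bar k$-algebra homomorphism $\Phi:A\to A[[\tau]]$ that reduces to the identity modulo $\tau$, that is, a Hasse–Schmidt derivation. We write $\dot\Phi(f)$ for the coefficient of $\tau$ in $\Phi(f)$.

**Proposition 2.1.1.** *Let $z,w\in A$, let $j:Y^*\to Y$ be the open set $z\ne0$, and let $P$ be a closed point with $z(P)=0$. Suppose there is a flow with $\Phi(z)=z$ and $\dot\Phi(w)(P)\ne0$. Then the stalk at $P$ of*
$$Rj_*\,\mathbb D\big(\mathcal L_\psi(w/z^M)\big)$$
*is zero, where $\mathbb D$ is Verdier duality on $Y^*$.*

*Proof.* We first split off the coordinate $w$, by the argument of Zariski's lemma on derivations. Put $w_0=w-w(P)$ and $B=\hat{\mathcal O}_{Y,P}$, and let $Y_1\subset Y$ be the subscheme $w_0=0$.

The flow extends to a continuous automorphism $\hat\Phi$ of $B[[\tau]]$ fixing $\tau$. We have
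$$\hat\Phi^{-1}(w_0)\equiv w_0-\dot\Phi(w)\tau\bmod\tau^2,$$
and $\dot\Phi(w)$ is a unit of $B$. By Weierstrass division, $B\to B[[\tau]]/\hat\Phi^{-1}(w_0)$ is an isomorphism. Composing it with $\hat\Phi$ gives an isomorphism
$$B\simeq(B/w_0)[[\tau]].$$
It sends $z$ to $z$, and $w_0$ to $\tau$ times a unit. After changing the variable $\tau$, it sends $w_0$ to $\tau$.

Thus $Y$ and $Y_1\times\mathbb A^1$ have isomorphic completed local rings over $\bar k[z,w]$, where $w$ is the second coordinate of $Y_1\times\mathbb A^1$. By Artin approximation [A, Corollary 2.6], they have a common étale neighbourhood over $\operatorname{Spec}\bar k[z,w]$. We may therefore assume that $Y=Y_1\times\mathbb A^1$.

Let $Y_1^*=Y_1\cap Y^*$. Then
$$\mathbb D\big(\mathcal L_\psi(w/z^M)\big)=\mathrm{pr}_1^*\mathcal F\otimes\mathcal L_\psi(-w/z^M),$$
where $\mathcal F$ is a shift of the dualizing complex of $Y_1^*$. The graph $\gamma:Y_1^*\to Y_1\times\mathbb A^1$ of the function $-z^{-M}$ is a closed immersion. Take the Fourier transform of $\gamma_*\mathcal F$ relative to $Y_1$. Up to the same shift, its versions with and without proper supports are
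$$j_!\big(\mathrm{pr}_1^*\mathcal F\otimes\mathcal L_\psi(-w/z^M)\big)\quad\text{and}\quad Rj_*\big(\mathrm{pr}_1^*\mathcal F\otimes\mathcal L_\psi(-w/z^M)\big).$$
The two versions of the Fourier transform are isomorphic [Lau, Théorème 1.3.1.1]. So the second complex vanishes on $z=0$. $\square$

### 2.2. Flows on $\mathcal X$

Let $A$ be the coordinate ring of $\mathcal X$ and $(z,\rho,c,x,y)$ its universal point. Define $s\in A[t]$ by
$$xy-cs=\mathbf D.$$
Put $R=A[t][[\tau]]$.

**Lemma 2.2.1.** *Let $\tilde c,\tilde x,\tilde y\in R$ reduce to $c,x,y$ modulo $\tau$, and suppose that*
$$\tilde x\tilde y\equiv\mathbf D\bmod\tilde cR,\qquad\tilde c\equiv c\bmod\boldsymbol\delta R.$$
*Let $\dot x,\dot y\in A[t]$ be the coefficients of $\tau$ in $\tilde x,\tilde y$. Then there is a flow on $\mathcal X$ with*
$$\Phi(z)=z,\qquad\dot\Phi(\mathcal W)=\operatorname{res}\frac{\dot x+\dot y}{c}.$$

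*Proof.* Suppose that $f\in R$ reduces modulo $\tau$ to a monic polynomial of degree $m$. Euclidean division, applied to one power of $\tau$ after another, writes each element of $R$ uniquely as $Qf+r$, with $Q\in R$ and $r\in A[[\tau]][t]$ of degree $<m$.

Dividing $t^T$ by $\tilde c$ gives $u\in1+\tau R$ such that $c^+=u\tilde c$ is a monic polynomial of degree $T$ over $A[[\tau]]$. Define $x^+$ so that $x^++\boldsymbol\alpha/2$ is the remainder of $\tilde x+\boldsymbol\alpha/2$ modulo $c^+$. Define $y^+$ in the same way. Then $x^+y^+\equiv\mathbf D\bmod c^+$.

Let $U$ be the remainder of $u$ modulo $\boldsymbol\delta$. Let $\rho^+$ be the remainder of $U(z^2t)\rho(t)$ modulo $\delta$. It is divisible by $\delta_1$, and
$$(\rho^+)^{[2T]}\equiv U\rho^{[2T]}\bmod\boldsymbol\delta.$$
Indeed, $\boldsymbol\delta$ is monic in $t$, so this congruence is a polynomial identity in $z$ and the coefficients of $U$ and $\rho$. It holds for invertible $z$ by the substitution $t\mapsto z^{-2}t$, and hence holds identically. Therefore
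$$c^+\equiv uc\equiv U\rho^{[2T]}\equiv(\rho^+)^{[2T]}\bmod\boldsymbol\delta.$$

So $(z,\rho^+,c^+,x^+,y^+)$ is an $A[[\tau]]$-point of $\mathcal X$ that reduces to the universal point. This is a flow fixing $z$. Since $x+\boldsymbol\alpha/2$ already has degree $<T$, the coefficient of $\tau$ in $x^+$ is the remainder of $\dot x$ modulo $c$. The same holds for $y^+$, which gives the formula for $\dot\Phi(\mathcal W)$. $\square$

Put $E=D^{[2\deg D]}$. Then $\mathbf D=z^{2n-2\deg D}E$, and at $z=0$ the polynomial $E$ is a nonzero monomial in $t$.

**Proposition 2.2.2.** *For every $h\in\bar k[t]$ there are flows on $\mathcal X$ fixing $z$ for which $\dot\Phi(\mathcal W)$ equals, respectively,*
$$\operatorname{res}\frac{h(x-y)}{c},\qquad\operatorname{res}\frac{h\boldsymbol\delta s}{c},\qquad\operatorname{res}\frac{h\boldsymbol\delta\,\big(E\,\partial(x+y)-x\,\partial E\big)}{c}.$$

*Proof.* We apply Lemma 2.2.1 three times. For the first flow, take
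$$\tilde c=c,\qquad\tilde x=(1+\tau h)x,\qquad\tilde y=(1+\tau h)^{-1}y.$$

For the second, take
$$\tilde c=c+\tau h\boldsymbol\delta y,\qquad\tilde x=x+\tau h\boldsymbol\delta s,\qquad\tilde y=y.$$
These satisfy $\tilde x\tilde y-\tilde cs=\mathbf D$.

For the third, put $\tilde t=t+\tau h\boldsymbol\delta E$. Expanding in powers of $\tau$ gives $E(\tilde t)=\eta E$, with $\eta\in R$ and $\eta\equiv1+\tau h\boldsymbol\delta\,\partial E\bmod\tau^2$. Hence also $\mathbf D(\tilde t)=\eta\mathbf D$. Take
$$\tilde c=c(\tilde t),\qquad\tilde x=\eta^{-1}x(\tilde t),\qquad\tilde y=y(\tilde t).$$
Then $\tilde x\tilde y-\tilde c\,\eta^{-1}s(\tilde t)=\mathbf D$. Since $\tilde t\equiv t\bmod\boldsymbol\delta$, we also have $\tilde c\equiv c\bmod\boldsymbol\delta$. $\square$

### 2.3. The stationary locus

By the perfectness of the residue pairing, the functions in Proposition 2.2.2 all vanish at a point of $\mathcal X_0=H\times C$ exactly when
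$$c\mid x-y,\qquad c\mid t^ds,\qquad c\mid t^d\big(E\,\partial(x+y)-x\,\partial E\big).\tag{3}$$
These conditions define a closed subset $Z\subset C$ that is stable under $\mathbb G_m$.

**Proposition 2.3.1.** *We have $\dim Z\le\lfloor d/2\rfloor+\nu$.*

*Proof.* Put $d'=\lfloor d/2\rfloor$ and let $(c,x,y)\in Z$. Since $\deg(x-y)<T$, the first condition in (3) gives $x=y$. Write
$$x=\beta t^{n/2}+\sum_{i<T}x_it^i,\qquad f=x^2-D_nt^n=cs.$$
The coefficient of $t^n$ in $f$ is $\beta^2-D_n$, so $f\ne0$. The second condition in (3) says that $c^2\mid t^df$. Consider
$$\Theta=2t\,\partial x-nx=\sum_{i<T}(2i-n)x_it^i.$$

**Lemma 2.3.2.** *The polynomial $c/t^{d'}$ divides $\Theta$.*

*Proof of the lemma.* Write $c=t^mc_1$ with $c_1(0)\ne0$. By (2), $d\le m\le T$.

We have $t^{2m-d}\mid x^2-D_nt^n$ and $n\ge2T-1$. So $x^2$ vanishes at $0$ to order at least $\min(2m-d,2T-1)$. Hence $t^{m-d'}$ divides $x$, and therefore divides $\Theta$.

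It remains to show that $c_1\mid\Theta$. We know that $c_1^2\mid f$.

Suppose $D_n\ne0$. Then $x$ is prime to $c_1$, because $x^2\equiv D_nt^n\bmod c_1$. Also $c_1$ divides $t\,\partial f-nf=x\Theta$. So $c_1\mid\Theta$.

Suppose $D_n=0$. Then $c_1^2\mid x^2$, so $c_1\mid x$. As $p$ is odd and $E$ is a nonzero monomial, the third condition in (3) gives $c_1\mid\partial x$. Again $c_1\mid\Theta$. $\square$

*End of the proof.* Let $Z'\subset Z$ be defined by the $d'$ equations
$$x_{T-1}=\dots=x_{T-d'}=0.$$
Each irreducible component of $Z$ is stable under $\mathbb G_m$, so it contains the origin, where these equations hold. Hence $\dim Z\le\dim Z'+d'$.

On $Z'$, the polynomial $\Theta$ has degree $<T-d'$ and is divisible by a polynomial of degree $T-d'$. So $\Theta=0$, which means that $x_i=0$ unless $2i\equiv n\bmod p$. Thus $x$ lies in an affine space of dimension $\nu$. For each $x$ there are finitely many $c$, since $c$ is a monic divisor of $f\ne0$. Therefore $\dim Z'\le\nu$. $\square$

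## 3. The complex $R\pi_!\mathcal L_\psi(W)$

### 3.1. Contraction

The following is a form of Springer's homotopy lemma [Sp].

**Lemma 3.1.1.** *Let $K$ be a complex on $\mathcal X^*$ that is pulled back from $X$ under (1). Then $R\Pi_*\,j_!K=0$.*

*Proof.* Let $j':\mathbb G_m\to\mathbb A^1$ be the inclusion. We have $\mu^{-1}(\mathcal X^*)=\mathbb G_m\times\mathcal X^*$, and so
$$\mu^*j_!K\simeq j'_!\bar{\mathbb Q}_\ell\boxtimes j_!K.$$
The restriction of $\mu$ to $\{1\}\times\mathcal X$ is the identity. Hence the identity of $R\Pi_*j_!K$ factors through $R(\Pi\mu)_*\mu^*j_!K$. By the Künneth formula, this last complex is
$$R\Gamma(\mathbb A^1,j'_!\bar{\mathbb Q}_\ell)\otimes R\Pi_*j_!K.$$
The first factor is zero. $\square$

### 3.2. The vanishing theorem

**Theorem 1.** *For every $\rho\in H(\bar k)$,*
$$H^i_c(X_\rho,\mathcal L_\psi(W))=0\quad\text{for }i>2T+\lfloor d/2\rfloor-d_1+\nu.$$

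*Proof.* We use two facts about the perverse $t$-structure. For an affine open immersion $j$, both $j_!$ and $Rj_*$ are exact [BBD, 4.1.3]. If the fibres of a morphism $f$ have dimension at most $\kappa$, then $Rf_*$ sends ${}^pD^{\ge0}$ into ${}^pD^{\ge-\kappa}$ [BBD, 4.2.4].

Put $N=2T-d_1$ and $\kappa=\lfloor d/2\rfloor+\nu$. By Lemma 1.1.1, $\mathcal X^*$ has dimension $N+1$. Therefore
$$K=\mathbb D\big(\mathcal L_\psi(\mathcal W/z^M)[N+1]\big)$$
lies in ${}^pD^{\ge0}(\mathcal X^*)$. In the distinguished triangle
$$j_!K\to Rj_*K\to\iota_*\iota^*Rj_*K\to$$
the first two terms lie in ${}^pD^{\ge0}$. So the third lies in ${}^pD^{\ge-1}$.

By Propositions 2.1.1 and 2.2.2, the third term is supported on $H\times Z$. By Proposition 2.3.1, the fibres of $H\times Z\to H$ have dimension at most $\kappa$. The complex $K$ is pulled back from $X$, so Lemma 3.1.1 gives
$$R\Pi_*Rj_*K\simeq R\Pi_*\iota_*\iota^*Rj_*K\in{}^pD^{\ge-1-\kappa}(H).$$

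Taking duals and using (1), we obtain
$$R\Gamma_c(\mathbb G_m,\bar{\mathbb Q}_\ell)\otimes R\pi_!\mathcal L_\psi(W)[N+1]\in{}^pD^{\le1+\kappa}(H).$$
Since $\bar{\mathbb Q}_\ell[-2]$ is a direct summand of $R\Gamma_c(\mathbb G_m,\bar{\mathbb Q}_\ell)$, it follows that
$$R\pi_!\mathcal L_\psi(W)\in{}^pD^{\le N+\kappa}(H).$$
All stalks of such a complex vanish in degrees above $N+\kappa$. By proper base change, the stalk at $\rho$ is $R\Gamma_c(X_\rho,\mathcal L_\psi(W))$. $\square$

# Part II. Applications

## 4. The Selberg range

### 4.1. Selberg's identity

We recall a classical identity together with its proof.

**Lemma 4.1.1.** *For $a,b\in k[t]$ and monic $c$,*
$$S(a,b;c)=\sum_{\substack{x,y\bmod c\\xy\equiv b}}e\Big(\frac{ax+y}c\Big)=\sum_{\substack{g\mid(a,b,c)\\g\text{ monic}}}|g|\,S\Big(1,\frac{ab}{g^2};\frac cg\Big).$$

*Proof.* By orthogonality,
$$S(a,b;c)=|c|^{-1}\sum_{x,x',y\bmod c}e\Big(\frac{ax+bx'+y(1-xx')}c\Big).$$
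Summing over $x'$ gives the first equality.

Now write $y=gy_1$, with $g=\gcd(y,c)$ and $y_1$ invertible modulo $c/g$. There are solutions $x$ only if $g\mid b$, and they then form the class of $(b/g)\bar y_1$ modulo $c/g$. The sum of $e(ax/c)$ over this class is zero unless $g\mid a$. If $g\mid a$, it equals
$$|g|\,e\Big(\frac{(ab/g^2)\,\bar y_1}{c/g}\Big).$$
Summing over $y_1$ gives the second equality. $\square$

### 4.2. The case $a=1$

We use the following bound of Wan and Zhang [WZ, §1.3]. Let $V\subset\mathbb A^N$ be cut out by $r$ polynomials of degree at most $m$, with $\dim V=N-r$, and let $f$ be a polynomial of degree at most $m$. Then
$$\sum_i\dim H^i_c(V\otimes\bar k,\mathcal L_\psi(f))\le\binom Nr(m+1)^N.\tag{4}$$
The earlier bound of Katz [K2] would serve equally well, with a larger constant in place of $37$.

**Proposition 4.2.1.** *Let $(D,\alpha)$ be non-resonant of degree $n\ge2T-1$, and suppose $\deg\delta\le T$. Then*
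$$\Big|\sum_{c\in\mathcal M_T(\delta,c_0)}S(1,D;c)\,e\Big(\frac\alpha c\Big)\Big|\le36^{n+1}\,\frac{|\delta|^{1/4}}{|\gcd(c_0,\delta)|^{1/2}}\;q^{T+\nu/2}.$$

*Proof.* Take $\delta_1=\gcd(c_0,\delta)$, and let $\rho$ be the remainder of $c_0$ modulo $\delta$. By Lemma 4.1.1, the sum equals the sum of $\psi(W)$ over $X_\rho(k)$.

Write $c=\rho+\delta c_1$, and introduce the polynomial $s$ of degree at most $n-T$ with $xy-cs=D$. The free coefficients of $c_1,x,y,s$ embed $X_\rho$ in an affine space of dimension
$$N=n+1+2T-d\le2n+2.$$
There $X_\rho$ is cut out by $n+1$ equations of degree at most $2$, and $W$ is linear. By Lemma 1.1.1, $\dim X_\rho=N-(n+1)$. So (4) bounds the total dimension of the cohomology by $6^N\le36^{n+1}$.

By Deligne's theorem [De], the eigenvalues of Frobenius on $H^i_c$ have absolute value at most $q^{i/2}$. Theorem 1 and the Grothendieck trace formula now give the result. $\square$

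### 4.3. The general case

**Theorem 2.** *Let $(ab,\alpha)$ be non-resonant of degree $n\ge2T-1$. Then*
$$\Big|\sum_{c\in\mathcal M_T(\delta,c_0)}S(a,b;c)\,e\Big(\frac\alpha c\Big)\Big|\le37^{n+1}\,\Delta\,q^{T+\nu/2},$$
*where $\Delta=1$ if $c_0=0$, and $\Delta=|\delta|^{1/4}$ otherwise.*

*Proof.* Apply Lemma 4.1.1, fix $g$ of degree $m\le T$, and write $c=gc_1$. We claim that the contribution of $g$ is at most
$$36^{n-2m+1}\,\Delta\,q^{T+\nu/2}.\tag{5}$$

If $m=T$, the contribution is at most $q^T$, and (5) holds.

Suppose $m<T$, and let $\alpha_g$ be the polynomial part of $\alpha/g$. Since $\deg c_1\ge1$, we have $e(\alpha/c)=e(\alpha_g/c_1)$. The pair $(ab/g^2,\alpha_g)$ has degree $n-2m\ge2(T-m)-1$. It is non-resonant, because division by the monic polynomial $g$ preserves leading coefficients. Moreover $\nu(n-2m,T-m)\le\nu(n,T)$.

The condition $gc_1\equiv c_0\bmod\delta$ either has no solution or defines one class modulo $\delta'=\delta/\gcd(g,\delta)$. That class is zero if $c_0=0$. If $\deg\delta'\le T-m$, Proposition 4.2.1 gives (5). Otherwise there is at most one $c_1$, and we apply the proposition with modulus $c_1$ and class zero. This proves (5).

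Finally, $\gcd(a,b)$ has at most $n/2$ prime factors. Hence
$$\sum_{g\mid(a,b)}36^{-2\deg g}\le(1-36^{-2})^{-n/2}\le(37/36)^n.\qquad\square$$

## 5. The Linnik range

### 5.1. The spectral bound

This subsection follows the method of [CPS], keeping track of the dependence on $D$. Let $F=k(t)$, let $\mathbf A$ be its ring of adeles, and let $G=\mathrm{GL}_2$.

We use one fact about $L^2(G(F)\backslash G(\mathbf A))$: the orthogonal complement of the $\mathrm{SL}_2(\mathbf A)$-invariant vectors is a direct integral of irreducible representations that are tempered at every place. This follows from the spectral decomposition [MW] and the Ramanujan conjecture, proved by Drinfeld [Dr] (see also [Laf, Théorème VI.10]).

Let $\sigma(D)\le2^{\deg D}$ be the number of monic divisors of $D$.

**Proposition 5.1.1.** *If $D\ne0$ and $n=\deg D\le2T-2$, then*
$$\Big|\sum_{c\in\mathcal M_T(\delta,c_0)}S(1,D;c)\Big|\le C(q,\delta)\,T\,\sigma(D)\,q^T.$$

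*Proof.* Write $\gamma=\begin{pmatrix}x&s\\c&y\end{pmatrix}$, and let $\mathfrak p$ be the maximal ideal of $\mathcal O_\infty=k[[t^{-1}]]$. Define $f=\prod_vf_v$ on $G(\mathbf A)$ as follows. For finite $v$, let $f_v$ be the characteristic function of the set
$$\gamma\in M_2(\mathcal O_v),\qquad\det\gamma\in D\,\mathcal O_v^\times,\qquad c\in c_0+\delta\,\mathcal O_v.$$
At infinity, put $f_\infty(\gamma)=e((x+y)/t^T)$ on the set
$$c\in t^T(1+\mathfrak p),\qquad x,y\in t^{T-1}\mathcal O_\infty,\qquad\det\gamma\in D(1+\mathfrak p),$$
and $f_\infty=0$ elsewhere. A rational $\gamma$ in the support of $f$ has determinant exactly $D$. By Lemma 4.1.1, the sum to be bounded is therefore
$$\Sigma=\sum_{\gamma\in G(F)}f(\gamma).$$

Let $\theta=\operatorname{diag}(t,1)$ and $\gamma^\flat=t^{1-T}\theta\gamma\theta^{-1}$. Since $n\le2T-2$, we have $s\in t^{T-2}\mathcal O_\infty$ on the support of $f_\infty$. On that support $\gamma^\flat$ is therefore integral, with determinant of valuation $2T-2-n$. Among such matrices, $f_\infty$ depends only on $\gamma^\flat$ modulo $\mathfrak p$ and on $\det\gamma$ modulo $1+\mathfrak p$.

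Give volume $1$ to the compact group
$$\mathbf K=\theta^{-1}G(\mathcal O_\infty)\theta\times\prod_{v\ne\infty}G(\mathcal O_v).$$
Let $\mathbf U\subset\mathbf K$ be its principal congruence subgroup of level $\delta\cdot\infty$. Then $f$ is bi-invariant under $\mathbf U$, and $\mathbf U$ depends only on $q$ and $\delta$. Put $\varphi(g)=\sum_{\gamma\in G(F)}1_{\mathbf U}(\gamma g)$, and let $\mathsf R$ be the right regular representation. Unfolding gives
$$\langle\mathsf R(f)\varphi,\varphi\rangle=\operatorname{vol}(\mathbf U)^2\,\Sigma.$$
Thus $|\Sigma|\le C(q,\delta)\,\|\mathsf R(f)\|$.

For $u\in\mathfrak p$, right translation by $\begin{pmatrix}1&u\\0&1\end{pmatrix}$ multiplies $f_\infty$ by $e(u)$. This is a nontrivial character of $\mathfrak p$. So $\mathsf R(f)$ kills the $\mathrm{SL}_2(\mathbf A)$-invariant vectors.

In a tempered representation of $G(F_v)$, the norm of $f_v$ is at most the norm of convolution by $|f_v|$ on $L^2(G(F_v))$. The characteristic function of the integral matrices with determinant of valuation $m$ has Satake transform
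$$q_v^{m/2}\sum_{i=0}^mz_1^iz_2^{m-i},$$
so its convolution norm is $(m+1)q_v^{m/2}$. Each $|f_v|$ is bounded by such a function, after the change $\gamma\mapsto\gamma^\flat$ if $v=\infty$. Hence
$$\|\mathsf R(f)\|\le\sigma(D)\,q^{n/2}\cdot(2T-1-n)\,q^{T-1-n/2}\le2T\sigma(D)\,q^{T-1}.\qquad\square$$

### 5.2. Selberg's estimate

**Theorem 3.** *For all nonzero $a,b\in k[t]$ and all $T\ge1$,*
$$\Big|\sum_{c\in\mathcal M_T(\delta,c_0)}S(a,b;c)\Big|\le C(q,\delta)\,T\,37^{\deg ab}\,q^{T+T/2p}.$$

*Proof.* If $\deg ab\ge2T-1$, apply Theorem 2 with $\alpha=0$, and use $\nu\le T/p+1$.

If $\deg ab\le2T-2$, apply Lemma 4.1.1. For every $g\mid(a,b)$ we have $\deg(ab/g^2)\le2(T-\deg g)-2$. As in 4.3, the quotient $c/g$ runs over the empty set or over one class modulo a divisor of $\delta$. So Proposition 5.1.1 bounds the contribution of $g$ by $C(q,\delta)T\sigma(ab)q^T$. There are at most $\sigma(ab)$ values of $g$, and $\sigma(ab)^2\le4^{\deg ab}$. $\square$

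Since $37^{\deg ab}=|ab|^{\log37/\log q}$, the estimate (S) follows whenever $q\ge37^{1/\varepsilon}$ and $p>1/(2\varepsilon)$.

## 6. Twists at a finite place

**Theorem 4.** *Let $a,b\in k[t]$ be nonzero with $\deg ab\le2T-4$. For all $m\ge1$ and all $\alpha\in k[t]$,*
$$\Big|\sum_{c\in\mathcal M_T(\delta,0),\ t\nmid c}S(a,b;c)\,e\Big(\frac{\alpha\bar c}{t^m}\Big)\Big|\le C(q,\delta)\,T\,37^{2T+2m}\,q^{T+T/2p}.$$

*Proof.* We may assume that $\deg\alpha<m$ and $t\nmid\delta$. For a rational function $f$ that is regular at the roots of $c$, put
$$e_c(f)=\psi\Big(\sum_{c(\xi)=0}\operatorname{Res}_{t=\xi}\frac{f\,dt}{c}\Big).$$
If $f$ is a polynomial, then $e_c(f)=e(f/c)$. The differential $\alpha\,dt/(t^mc)$ is regular at infinity. So the residue theorem gives $e(\alpha\bar c/t^m)=e_c(-\alpha t^{-m})$.

Replace $x$ by $t^ix$ in the Kloosterman sum, where $i=T-2-\deg a$. The summand becomes
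$$\sum_{x\in(k[t]/c)^\times}e_c\big(t^iax+t^{-i}b\bar x-\alpha t^{-m}\big).$$
Both $t^ia$ and $t^{-i}b$ are Laurent polynomials of degree at most $T-2$.

Fix $\lambda=c(0)\in k^\times$, put $u=1/t$, and write $c(t)=\lambda u^{-T}c^*(u)$. Then $c^*$ runs over the monic polynomials of degree $T$ that satisfy $c^*(0)=\lambda^{-1}$ and are divisible by $\delta^*$, the monic reversal of $\delta$. These conditions define one class modulo $u\delta^*$. We have
$$\frac{dt}c=-\lambda^{-1}u^{T-2}\,\frac{du}{c^*}.$$
In the variable $u$, the summand is therefore $S(a^*,b^*;c^*)\,e(\alpha^*/c^*)$, where
$$a^*=-\lambda^{-1}u^{T-2}t^ia,\qquad b^*=-\lambda^{-1}u^{T-2}t^{-i}b,\qquad\alpha^*=\lambda^{-1}u^{T-2+m}\alpha.$$
These are polynomials in $u$, with $\deg a^*b^*\le2T-4$ and $\deg\alpha^*\le T-2+m$.

If $\deg\alpha^*<T$, the twist is constant, and Theorem 3 applies. Otherwise $2\deg\alpha^*\ge2T>\deg a^*b^*$. The pair $(a^*b^*,\alpha^*)$ is then non-resonant, of degree between $2T$ and $2T+2m-4$, and Theorem 2 applies. It remains to sum over the $q-1$ values of $\lambda$. $\square$

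## 7. Further remarks

### 7.1. The term $\nu$

The term $\nu$ cannot be omitted from Theorems 1 and 2. Take $T=2$, $D=\delta=1$ and $\alpha=t^3$, and write $c=(t-w)^2-u$. Then $\operatorname{res}(\alpha/c)=3w^2+u$.

With $x\equiv x_0+x_1(t-w)$ and $y\equiv y_0+y_1(t-w)$, the congruence $xy\equiv1$ reads
$$x_0y_0+ux_1y_1=1,\qquad x_0y_1+x_1y_0=0.$$
The terms with $x_1y_1=0$ cancel in the sum over $u$. The others are given by $x_0=vx_1$, $y_0=-vy_1$ and $u=v^2+1/(x_1y_1)$. So the whole sum is
$$\sum_{w\in k}\psi(3w^2)\ \sum_{v\in k}\psi(v^2)\sum_{x_1,y_1\in k^\times}\psi\Big(x_1+y_1+\frac1{x_1y_1}\Big).$$

The last factor is a hyper-Kloosterman sum. By Deligne, it is a sum of three Frobenius eigenvalues of absolute value $q$. For $p>3$ we have $\nu=0$, and the product is $O(q^2)$. For $p=3$ we have $\nu=1$, and the product has order $q^{5/2}$ over infinitely many extensions of $\mathbb F_3$. We do not know whether a loss proportional to $T/p$ really occurs.

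### 7.2. Resonance

Suppose $\beta^2=D_n$ and $\delta=1$. Then $Z$ contains every triple $(c,\beta t^{n/2},\beta t^{n/2})$, so $\dim Z\ge T$. The argument then gives no better exponent than Weil's. This happens in particular when $\alpha^2=4ab$. Our method does not reach these twists, which are included in the conjecture of [BKS].
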